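# Multifractal Spectrum of a Single Absorbing Random Walk in Three Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider stationary diffusion towards an absorbing Brownian chain in three dimensions. We prove that the ensemble spectral function, on both of its branches and wherever it is positive, gives the Hausdorff dimensions of the singularity sets of almost every single absorber. We also determine the site averaged moments of every real order. They follow the ensemble moments between two finite critical orders and freeze outside this interval.

**Key words:** harmonic measure, spectral function, Brownian intersection exponents, self-averaging.

## 1. Introduction

A measure on a fractal usually needs a continuum of exponents for its description. These are collected in a spectral function $f(\alpha)$, which is meant to be the dimension of the set where the measure has Hölder exponent $\alpha$ [1,2]. Cates and Witten [3] applied this idea to the flux of diffusing particles onto a polymer. Von Ferber and Holovatch [4] obtained the moment exponents $\lambda(n)$ and $f(\alpha)$ to third order in $\varepsilon=4-d$. The underlying star exponents are now known to fourth order [5], and there are simulations in $d=3$ [6]. All these works average over the ensemble of absorbers. As stressed in [4], it is then unclear whether $f(\alpha)$ is the dimension of anything, and whether one absorber has the same moments as the ensemble.

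In the plane these questions can be attacked with conformal maps [7,8,9]. In three dimensions, for a random walk absorber and $n>0$, $\lambda(n)$ is a Brownian intersection exponent, known to be strictly concave [10] and analytic [11]. Lawler [12] related it to the spectrum of a single path. Positive moments, however, describe only the increasing branch of $f$. To our knowledge the decreasing branch, which describes the screened parts of the chain, has not been established in $d=3$.

In this paper, we prove the multifractal formalism for both branches of the random walk absorber directly in $d=3$. We also find exactly when a site average may be replaced by an ensemble average. The transition that ends this range is analogous to the one in random cascades [13].

## 2. The Model and the Two Averages

Let $W_t$, $t\in\mathbb R$, be a two-sided Brownian motion in $\mathbb R^3$. The absorber is $K=W[-1,1]$. The field $\rho(y)$ is the probability that an independent Brownian *particle* started at $y$ never touches $K$. Outside $K$,
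$$1-\rho(y)=\int\frac{e(dz)}{|y-z|},$$
where the equilibrium measure $e$ describes the flux. The harmonic measure is $\mu=e/e(K)$, and its singularity sets are
$$E_\alpha=\Big\{x\in W(-1,1):\ \lim_{r\to0}\frac{\ln\mu(B(x,r))}{\ln r}=\alpha\Big\}.$$
Let $\bar\rho(x,r)$ be the mean of $\rho$ over the sphere $\partial B(x,r)$. The *site average* over the bulk of one absorber is
$$\mathcal M_n(r)=\int_{-1/2}^{1/2}\bar\rho(W_t,r)^n\,dt .$$

Seen from one of its points, an infinite chain consists of two independent Brownian *arms*. Let $F$ be their joint trace. Let $B_s$ and $S_s$ be the ball and sphere of radius $e^s$ about that point; we call $s$ a *level*. Put
$$Z(s,s')=\sup_{y\in S_s}P_y(\text{the particle reaches }S_{s'}\text{ without touching }F),\qquad Y_N=-\ln Z(0,N).$$
With $\langle\cdot\rangle$ the *ensemble average*, the exponents of [3,4] are
$$\lambda(n)=-\lim_{N\to\infty}N^{-1}\ln\langle Z(0,N)^n\rangle. \tag{1}$$

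**Theorem 1.** *The variables $Y_N/N$ obey a large deviation principle with a convex rate function $I$. It is finite on $(0,\infty)$, has minimum $0$, and $\kappa=\lim_{a\to\infty}I(a)/a\in(0,\infty]$. For real $n\ne-\kappa$ the limit (1) exists in $[-\infty,\infty)$ and*
$$\lambda(n)=\inf_{a\ge0}\,[na+I(a)]. \tag{2}$$
*The equation $I(a)=2$ has exactly two solutions $0<a_-<a_+<\infty$.*

At $n=-\kappa$ we define $\lambda$ by (2). The spectral function of [4] is then
$$f(\alpha)=\inf_n\,[2+n(\alpha-1)-\lambda(n)]=2-I(\alpha-1),$$
with zeros $\alpha_\pm=1+a_\pm$. Let $-n_+$ be the left derivative of $I$ at $a_-$, and $-n_-$ the right derivative at $a_+$. Our main result is the following.

**Theorem 2.**

*(a) For each $\alpha\in(\alpha_-,\alpha_+)$, almost surely $\dim_HE_\alpha=f(\alpha)$. Almost surely $E_\alpha$ is empty for all $\alpha\notin[\alpha_-,\alpha_+]$.*

*(b) Almost surely, the largest and smallest values of $\bar\rho(W_t,r)$ over $|t|\le1/2$ are $r^{a_-+o(1)}$ and $r^{a_++o(1)}$.*

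*(c) One has $-\infty<n_-<0$ and $2<n_+<\infty$. Almost surely, for all real $n$,*
$$\lim_{r\to0}\frac{\ln\mathcal M_n(r)}{\ln r}=\begin{cases}2+na_+,&n\le n_-,\\ \lambda(n),&n_-\le n\le n_+,\\ 2+na_-,&n\ge n_+.\end{cases}$$
*Outside $[n_-,n_+]$ this limit is strictly larger than $\lambda(n)$.*

Besides textbook facts, the proofs use three results.

* **Boundary Harnack principle** [11]. Let $U$ be a domain and $U'\subset U$ compact. Let $\mathcal W$ be the trace of finitely many independent Brownian motions with given starting points. Almost surely there is $M<\infty$ with the following property. If $F'\subset\mathcal W$ is closed, and $u,v$ are bounded positive harmonic functions on $U\setminus F'$ that vanish continuously at the regular points of $F'\cap U$, then
$$u(y)v(y')\le M\,u(y')v(y),\qquad y,y'\in U'\setminus F'. \tag{3}$$
* **Intersection exponents.** Let $\tilde Z_N$ be the probability that a particle started at $(1,0,0)$ reaches $S_N$ without touching $k$ arms stopped on $S_N$. For $n>0$, $\langle\tilde Z_N^n\rangle=e^{-\xi(k,n)N+o(N)}$. The function $\xi(k,\cdot)$ is strictly concave [10], and $\xi(1,2)=\xi(2,1)=1$ [14].
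* **Kaufman's theorem** [15]. Almost surely $\dim_HW(\mathcal T)=2\dim_H\mathcal T$ for all time sets $\mathcal T$.

## 3. The Ensemble Exponents and the Spectral Function

The plan is to cut the chain at levels where the field forgets its past, and to reassemble the pieces.

Levels are integers unless stated otherwise. Constants $c,C$ are absolute, and $c_M,C_M$ depend only on $M$. We write $T_s$ for the first time an arm hits $S_s$, $A(s,s')$ for the open shell between two levels, and $p_s=(e^s,0,0)$. The part of the closed shell within angle $1/M$ of the positive first axis is $\Gamma_M(s,s')$. Since lines are polar, $F$ almost surely disconnects no domain.

The quantity $Z(s,s')$ increases in $s$ and decreases in $s'$. It is submultiplicative, and its law depends only on $s'-s$. Define also
$$\zeta(s,s')=\sup_{y\in S_s}P_y(\text{the particle reaches }S_{s'+1}\text{ before }F\cup B_{s-1}),$$
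which depends only on $F\cap A(s-1,s'+1)$. A particle on $S_s$ hits $B_{s-1}$ with probability $1/e$. Restarting it there, as in [16], gives
$$\tfrac12Z(s,s'+1)\le\zeta(s,s')\le Z(s,s'+1). \tag{4}$$

### 3.1. Decoupling of levels

Fix a progression $\Lambda$ of levels with step 10, inside an interval of length $N\ge1$. A *visit* to $s\in\Lambda$ is a piece of an arm that starts on entering the closure of $A(s-2,s+2)$ and ends on next leaving $A(s-3,s+3)$. A *standard visit* starts uniformly on $S_{s-2}$ or $S_{s+2}$, with equal probabilities. Let $J$ be the total number of visits, and let $\langle\cdot\rangle_m$ be the average over $m$ independent standard visits.

**Lemma 1.** *For $w\ge CN$, $P(J>w)\le e^{-cw}$. If $\Phi_s\ge0$ depends only on the visits to $s$, then for $w\ge1$*
$$\Big\langle\prod_{s\in\Lambda}\Phi_s;\ J\le w\Big\rangle\le C^w\max_{\sum m_s\le w}\ \prod_{s\in\Lambda}\langle\Phi_s\rangle_{m_s}.$$

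*Proof.* The successive distinct levels reached by an arm form a walk that steps up with probability $e/(e+1)$. Start it at the lowest shell. After $k$ steps it is below the top of the highest shell with probability at most $Ce^{N/2}(2\sqrt e/(e+1))^k$. Each visit uses at least one step, so summing over $k>w/2$ gives the first claim.

A visit ends at least one level away from all the shells, and the next visit goes to the same or a neighbouring member of $\Lambda$. By the Poisson kernels of a ball and its exterior, its starting point has density at most $C$ relative to the standard one. Apply the strong Markov property at each visit and sum over the at most $C^w$ itineraries. ∎

### 3.2. Strong screening is rare

**Lemma 2.** *For $w\ge CN$, $P(Y_N>w)\le e^{-cw}$.*

*Proof.* Let $v(y)$ be the probability of never touching $F\cap B_N$, and put $\psi=\ln v$. Then $Z(0,N)\ge\sup_{B_0}v$, and Harnack's inequality gives $|\nabla\psi|\le3/\mathrm{dist}(\cdot,F)$.

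*Step 1: a local bound.* For a cube $D$ of side $\ell$ and $j\ge0$, put
$$b_j(D)=2^j\ell^{-3}\,\mathrm{vol}\{x\in D:\mathrm{dist}(x,F)\le2^{-j}\ell\}.$$
Let $q_j(D)$ be the probability that the segment between two independent uniform points of $D$ comes within $2^{-j}\ell$ of $F$. Put $U(D)=1+\sum_jb_jq_j^2$. We claim that for each $\eta>0$ there is a number $\psi_D$ such that
$$|\psi-\psi_D|\le C_\eta U(D)\quad\text{outside a fraction }\eta\text{ of }D. \tag{5}$$

Almost every segment misses $F$, so there is a first $j_*$ with $q_{j_*}\le\eta/2$. A uniform point on the random segment has density at most $8\ell^{-3}$. Hence the segments that keep distance $2^{-j_*}\ell$ from $F$ contribute at most $C(1+\sum_{j<j_*}b_j)\le C\eta^{-2}U(D)$ to the mean of $\int|\nabla\psi|$ along the segment. By Markov's inequality, $|\psi(x)-\psi(y)|\le C_\eta U(D)$ for all but a fraction $\eta$ of pairs. Fubini's theorem gives (5).

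*Step 2: subdivision.* Let $Q_s$ be the axis-parallel cube with centre $p_s$ and side $1.2e^s$. For $k\ge20$, cut it into $k^3$ cells and enlarge each threefold about its centre, obtaining cubes $D_i$. Set
$$X_s=\min_{k\ge20}\ k^{-2}\sum_iU(D_i).$$
This depends only on the visits to $s$.

Adjacent $D_i$ share two thirds of their volume. For small $\eta$, (5) therefore gives $|\psi_{D_i}-\psi_{D_{i'}}|\le C_\eta(U(D_i)+U(D_{i'}))$. By the discrete $L^1$ Poincaré inequality, the mean deviation of the $\psi_{D_i}$ from their average is at most $C_\eta k^{-2}\sum_iU(D_i)$. So $\psi$ is within $C'_\eta X_s$ of a constant outside a fraction $28\eta$ of $Q_s$.

Fix $\eta$ so small that these good parts of $Q_s$ and $Q_{s+1}$ must meet. Since $Q_{-1}\subset B_0$ and $v\ge1/2$ on $Q_{N+2}$,
$$Y_N\le\ln2+C\sum_{s=-1}^{N+2}X_s. \tag{6}$$

*Step 3: moments of $X_s$.* By scaling take $s=0$. Fix $k\ge20$ and $j$, and put $\ell_i=b_j(D_i)+(j+1)q_j(D_i)$ for $i\in\{1,\dots,k\}^3$. This has the form $\int1\{F\cap H\ne\emptyset\}\,\pi_i(dH)$, where $H$ runs over balls and tubes within $C/k$ of the centre $z_i$ of $D_i$. Uniformly in $j$,
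$$\int P_y(\text{hit }H)\,\pi_i(dH)\le\frac C{1+k|y-z_i|}. \tag{7}$$

For the balls, (7) follows from $P_y(\text{hit }B(x,r))\le r/|y-x|$. For the tubes, measure lengths in units of the side of $D_i$ and prolong each segment by one unit at both ends. The Newtonian potential of its length measure is at least $c(j+1)$ on the tube, so the hitting probability is at most $C/(j+1)$ times this potential. The potential is at most $C(1+\ln_+(1/\mathrm{dist}(y,\text{line})))$, which has bounded mean over the random line. Far away it decays as the inverse distance. This proves (7).

We now combine Kac's moment argument with a Gaussian comparison of Dynkin's type [17]. Put $G(i,i')=(1+|i-i'|)^{-1}$. To bound $\langle\ell_{i_1}\cdots\ell_{i_n}\rangle_m$, assign each of the $n$ sets to a visit that hits it, and order the sets of each visit by hitting time. By (7), a passage from index $i$ to $i'$ costs at most $CG(i,i')$. The first set of a visit costs at most $C/k$, because the starting point is uniform on a sphere.

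Since $G\ge c/k$, we may join the lists of the $m$ visits into one cycle at a cost $C^n$. Each cycle arises at most $n2^{n+m}$ times. The kernel $G=\int_0^\infty e^{-x}e^{-x|i-i'|}dx$ is positive definite, so it is the covariance of a centred Gaussian field $\varphi$. Wick's formula for $\mathbb E\prod_l\varphi_{i_l}^2$ has positive terms and contains all these cycles. Taking $n=3k$ and summing over the indices gives
$$\Big\langle\Big(\sum_i\ell_i^3\Big)^k\Big\rangle_m\le C^{k+m}\,\mathbb E\|\varphi\|_6^{6k}.$$

Here $\mathbb E\|\varphi\|_6\le C\sqrt k$. The discrete Hardy–Littlewood–Sobolev inequality gives $\mathrm{Var}\sum_ig_i\varphi_i\le C\|g\|_{6/5}^2$. Gaussian concentration [17] then yields $\mathbb E\|\varphi\|_6^{6k}\le C^kk^{3k}$.

As $b_jq_j^2\le(j+1)^{-2}\ell_i^3$, Minkowski's inequality in $j$ gives $\langle X_s^k\rangle_m\le C^{k+m}k^k$. Consequently $\langle e^{\theta X_s}\rangle_m\le C^{1+m}$ for some absolute $\theta>0$.

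*Step 4.* Split the sum in (6) into ten progressions. For each, Lemma 1 gives
$$P\Big(\sum_{s\in\Lambda}X_s>w\Big)\le P(J>\epsilon w)+C^{N+\epsilon w}e^{-\theta w}.$$
Fix $\epsilon$ small and take $w\ge CN/\epsilon$. ∎

### 3.3. Gates

Say that a set has *property $H_M$ at level $s$* if (3) holds for it with $U=A(s-1,s+1)$ and $U'=S_s$. Shells of this kind were used for a coupling in [11]. Call $s$ an *$M$-gate* if:

* $F$ has property $H_M$ at level $s$;
* $F$ avoids $\Gamma_M(s-2,s+2)$;
* the arms cross $A(s-2,s-1)$ and $A(s+1,s+2)$ at most $M$ times in total.

The first two conditions imply, for $u$ as in (3),
$$\sup_{S_s}u\le C_M\,u(p_s). \tag{8}$$
To see this, take for $v$ the probability of leaving the shell without touching $F$. Then $v\le1$, and $v(p_s)\ge c_M$ because the cone is free.

**Lemma 3.** *Given $A>0$ and $\delta\in(0,1)$, there is $M$ such that, for large $N$, a given interval of $\delta N$ levels contains no $M$-gate with probability at most $e^{-AN}$.*

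*Proof.* Choose $A'$ with $P(J>A'N)\le e^{-2AN}$. If $J\le A'N$, at least $\delta N/22$ levels of the progression have at most $m_0=22A'/\delta$ visits. For at most $m_0$ standard visits, the probability $\epsilon_M$ of not forming an $M$-gate tends to zero as $M\to\infty$. This follows from the boundary Harnack principle, polarity of lines and continuity of paths. Lemma 1 bounds the probability in question by $e^{-2AN}+C^{A'N}\epsilon_M^{\delta N/22}$. ∎

### 3.4. Blocks and chains

A *block* of length $L\ge10$ at level $s$ is the pair of pieces of the arms from $T_{s-3}$ to $T_{s+L+3}$. Its *depth* is $-\ln\zeta(s,s+L)$, computed with its own trace. It is *$M$-good* if this trace has property $H_M$ at levels $s$ and $s+L$ and avoids
$$B_{s-4}\cup\Gamma_M(s-4,s+2)\cup\Gamma_M(s+L-2,s+L+3).$$
Let $P_{M,L}(\mathcal J)$ be the probability that a block is $M$-good and has depth$/L\in\mathcal J$.

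The next block is placed at level $s+L+7$. The pieces in between, from $T_{s+L+3}$ to $T_{s+L+4}$, form a *link*. A link is good if it avoids $B_{s+L+2}\cup\Gamma_{2M}(s+L+2,s+L+4)$ and each piece lasts at most $e^{2(s+L)}$. Here $M$ is the larger parameter of the two blocks.

The exit density of a shell with $\Gamma_{2M}$ removed, restricted to such durations, is bounded below between points outside $\Gamma_M$. So if the previous block is good, and $\mathcal B$ is an event on the next block implying that it is good, then
$$P(\text{the link is good},\ \mathcal B\mid\text{past})\ge c_M\,P(\mathcal B). \tag{9}$$

A *chain* is a sequence of good blocks joined by good links. It is *closed* if afterwards neither arm comes back to the sphere one level below its end. This has conditional probability $(1-1/e)^2$. In a closed chain, $F$ coincides in $A(s-1,s+L+1)$ with the trace of the corresponding block. Between consecutive blocks it avoids $\Gamma_{2M}(s+L-2,s+L+9)$.

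**Lemma 4.** *Consider a closed chain of $k$ blocks with levels $s_i$, lengths $L_i$ and depths $d_i$, and put $s^*=s_k+L_k+1$. Let $u\not\equiv0$ be the expectation of a bounded nonnegative function of the particle's exit point from $B_{s^*}$, on the event that it has not touched $F$. Put $u^*(s)=\sup_{S_s}u$. For $i<k$, with $M$ the parameter of the $i$th link,*
$$\big|\ln u^*(s_{i+1})-\ln u^*(s_i)-d_i\big|\le C_M .$$
*In particular, $|\ln Z(s_1,s^*)+\sum_id_i|\le kC_M$ if all blocks are $M$-good.*

*Proof.* The function $u^*$ is nondecreasing, so (4) gives $u^*(s_i)\le2e^{-d_i}u^*(s_{i+1})$.

For the converse put $s'=s_i+L_i$. Let $v\le1$ be the probability of reaching $S_{s'+1}$ before $F\cup B_{s_i-1}$. By (3), $u\ge M^{-1}u(p_{s'})\,v$ on $S_{s'}$. The strong Markov property carries this inequality to $S_{s_i}$, so $u^*(s_i)\ge M^{-1}e^{-d_i}u(p_{s'})$. Harnack's inequality along the free cone and (8) give
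$$u(p_{s'})\ge c_Mu(p_{s_{i+1}})\ge c'_Mu^*(s_{i+1}).$$
For the last claim take boundary value 1, and use (4) in the last block. ∎

**Lemma 5.** *For $L=j-i\ge10$,*
$$P\big(i,j\text{ are }M\text{-gates},\ -L^{-1}\ln\zeta(i,j)\in\mathcal J\big)\le C_M\,P_{2M,L}(\mathcal J).$$

*Proof.* An *inner piece* of an arm runs from an entrance into the closure of $A(i-1,j+1)$ to the next exit from $A(i-2,j+2)$. The other pieces are *outer*. The event on the left implies the following event, which is determined by the inner pieces:

* $H_M$ holds at $i$ and $j$, and $\zeta(i,j)$ is as required;
* the inner pieces avoid $\Gamma_M(i-2,i+2)\cup\Gamma_M(j-2,j+2)$;
* there are at most $2M+4$ outer pieces.

Given the inner pieces, the outer ones are independent Brownian paths conditioned on their endpoints. The last piece of each arm is conditioned never to return.

Require the outer pieces at the lower end to stay in $A(i-4,i-1)\setminus\Gamma_{2M}(i-4,i-1)$. Require those at the upper end to stay in $A(j+1,j+3)\setminus\Gamma_{2M}(j+1,j+3)$. The first piece of an arm is constrained only after $T_{i-3}$, and the last only until $T_{j+3}$.

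Each requirement has conditional probability at least $c_M$. Indeed, that probability is a ratio of positive continuous Poisson kernels, or of their integrals, and the endpoints lie outside $\Gamma_M$. When all requirements hold, the block at level $i$ contains every inner piece. It is $2M$-good and has depth $-\ln\zeta(i,j)$. ∎

### 3.5. Proof of Theorem 1

*The rate function.* For $a\ge0$, let $I(a)$ be the infimum of the $\gamma\ge0$ with the following property: for each $\delta>0$ there is $M$ such that
$$P_{M,L}([a-\delta,a+\delta])\ge e^{-(\gamma+\delta)L}\quad\text{for infinitely many }L. \tag{10}$$
This function is lower semicontinuous. By a finite covering, for every $M$ and compact $\mathcal J$,
$$\limsup_{L\to\infty}L^{-1}\ln P_{M,L}(\mathcal J)\le-\min_{\mathcal J}I. \tag{11}$$

A chain of $M$-good blocks is itself an $M$-good block. Its probability and depth are controlled by (9) and Lemma 4, and the constants are negligible once the blocks are long. Mixing two types of blocks in any proportion therefore shows that $I$ is convex.

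*Lower bound.* Take a closed chain of long blocks of type (10), starting at level 0, whose last block is the first to reach beyond level $N$. Apply Lemma 4 with and without that block, and use the monotonicity of $Z$. For every $\delta>0$ we get
$$P(|Y_N-aN|\le\delta N)\ge e^{-I(a)N-o(N)}.$$

*Upper bounds.* Put $I_-(a)=\min_{a'\le a}I(a')$ and $I_+(a)=\inf_{a'\ge a}I(a')$. We claim
$$\limsup N^{-1}\ln P(Y_N\le aN)\le-I_-(a),\qquad \limsup N^{-1}\ln P(Y_N\ge aN)\le-I_+(a). \tag{12}$$

Except with probability $2e^{-AN}$, Lemma 3 supplies $M$-gates $i\in[0,\delta N]$ and $j\in[N-\delta N-1,N-1]$. If $Y_N\le aN$, then $-\ln\zeta(i,j)\le aN+1$ by (4). Sum Lemma 5 over $i,j$ and use (11). Letting $\delta\to0$ and $A\to\infty$ gives the first bound.

For the second, take gates $i\in[-\delta N,0]$ and $j\in[N,N+\delta N]$. Then $Y_N\ge aN$ implies $-\ln\zeta(i,j)\ge aN$. By Lemma 2 this depth is at most $A'N$ except with probability $e^{-AN}$, so (11) applies again.

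Lemma 2 and (12) show that $I$ has a zero. As $I$ is convex, (12) yields the upper bound for all closed sets. Lemma 2 and the lower bound give $I(a)\ge ca$ for large $a$, so $\kappa>0$.

*Finiteness.* Confine the arms between $T_{-1}$ and $T_{N+1}$ to a thin cone about the negative first axis, and forbid later returns to $B_N$. This has probability at least $e^{-C'N}$, with $C'$ depending on the cone. The exponent for a particle to avoid the cone tends to zero with its opening. Thus $I_-(a)<\infty$ for all $a>0$.

For large $a$, let an arm go from $S_s$ to $S_{s+1}$ and back $m$ times in succession, between $T_s$ and $T_{s+2}$. This has probability $c^m$. A particle path from $S_{s+1/2}$ is almost surely nonpolar, so each round trip hits it with conditional probability bounded below. The probability of crossing the shell while avoiding these trips therefore tends to zero in mean, for a uniform start on $S_{s+1/2}$. By subharmonicity the same holds for the supremum over $S_s$.

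Hence for large $m$ these trips force $Z(s,s+1)\le e^{-3a}$ with positive probability. Repeating this at all even levels gives $I_+(a)<\infty$. By convexity, $I$ is finite on $(0,\infty)$.

*Moments.* For $n\ge0$, (2) is Varadhan's lemma [18]. For $-\kappa<n<0$, choose $q\in(|n|,\kappa)$ and $A$ with $I_+(A)>qA$. For large $N$ and $w\ge AN$, monotonicity and (12) give
$$P(Y_N\ge w)\le P(Y_{\lfloor w/A\rfloor}\ge w)\le e^{-qw}.$$
This is the tail condition in Varadhan's lemma. For $n<-\kappa$ the lower bound gives $\lambda(n)=-\infty$.

Next, $\lambda(n)=\xi(2,n)$ for $n>0$. With fixed conditional probability the arms do not return to $B_{N-1}$ after $T_N$, and then $Z(0,N-1)\ge\tilde Z_N$. Conversely, if $s\in[0,\delta N]$ is a gate, (8) bounds $Z(0,N)$ by $C_M$ times a copy of $\tilde Z_{N-s}$. Lemma 3 completes the comparison.

Avoiding two arms is harder than avoiding either one. By their independence, $\lambda(4)\ge2\xi(1,2)=2$. A nondecreasing strictly concave function is strictly increasing, so $\lambda(5)>2$. Thus $I(a)\ge\lambda(5)-5a>2$ near $a=0$. Convexity now gives exactly two solutions of $I=2$. ∎

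## 4. The Spectrum of a Single Absorber

Put $\rho^*(x,r)=\sup_{B(x,r)}\rho$. By subharmonicity,
$$c\,\rho^*(x,r/2)\le\bar\rho(x,r)\le\rho^*(x,r),$$
so the two quantities have the same exponents.

### 4.1. Upper bounds

Let $t$ range over a compact subinterval of $(-1,1)$, and let $r=e^{-N}$. For $a>0$, uniformly in $t$,
$$P(\rho^*(W_t,r)\ge r^a)\le r^{I_-(a)+o(1)},\qquad P(\rho^*(W_t,r)\le r^a)\le r^{I_+(a)+o(1)}. \tag{13}$$

To prove this, centre the arms at $W_t$. Except with superexponentially small probability, they reach level $-\delta N$ before the ends of $K$, and $K\subset B(W_t,e^{\delta N}/2)$. Then $\rho^*\ge\frac12Z(-N,\delta N)$.

Also, $\rho^*$ is at most $Z(-N,-\delta N)$ computed with the arms stopped at level $-\delta N$. With fixed conditional probability they never return to level $-\delta N-1$, and this bound is then at most $Z(-N,-\delta N-1)$. Now (12) and the continuity of $I_\pm$ give (13) as $\delta\to0$.

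Take a time grid of spacing $r^{2+\delta}$. By Lévy's modulus of continuity, for small $r$ every $W_t$ is within $r/10$ of the path at a grid time. Counting grid times with (13), and using $\max(I_-,I_+)=I$, shows that the points where $\rho^*=r^{a+o(1)}$ have dimension at most $2-I(a)$.

The same count and the Borel–Cantelli lemma give, almost surely for every $\delta>0$ and all small $r$,
$$r^{a_++\delta}\le\rho^*(W_t,r)\le r^{a_--\delta}\quad\text{for all such }t. \tag{14}$$

In particular $\bar\rho(x,r)\to0$ for $x\in W(-1,1)$. Newton's theorem then gives
$$\bar\rho(x,r)=\int_0^re(B(x,r'))\,r'^{-2}\,dr'. \tag{15}$$
Hence $e(B(x,r))\le2r\bar\rho(x,2r)$ and
$$e(B(x,r))\ge r^{1+\delta}\big[\bar\rho(x,r)-\bar\rho(x,r^{1+\delta})\big].$$
Together with (15), these show that for $a>0$ one has $x\in E_{1+a}$ exactly when $\bar\rho(x,r)=r^{a+o(1)}$. With (14), this proves the upper bound and the emptiness statement in Theorem 2(a).

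### 4.2. Points with a prescribed exponent

**Lemma 6.** *Let $a\in(a_-,a_+)$ and $0<\beta<1-I(a)/2$. Almost surely there is a compact set $\mathcal T\subset[0,1/4]$ with $\dim_H\mathcal T\ge\beta$ on which $\rho^*(W_t,r)=r^{a+o(1)}$ uniformly.*

*Proof.* We use a second moment over times, as Lawler did for cut points [19]. Write $I=I(a)$.

*The events.* Number blocks inwards. Block $k$ has length $L_k$ and lies at level $-\sigma_k-L_k$, where $\sigma_1=0$ and $\sigma_{k+1}=\sigma_k+L_k+7$. Let $\mathcal B_k$ be the event that it is $M_k$-good, that its depth is within $\delta_kL_k$ of $aL_k$, and that each of its pieces lasts at most $L_k^2e^{-2\sigma_k}$. The last condition fails with probability at most $Ce^{-cL_k^2}$. So (10) allows us to arrange
$$P_k:=P(\mathcal B_k)\ge e^{-(I+\delta_k)L_k},\qquad\delta_k\to0.$$
Choose each type of block long enough, and repeat it often enough before passing to the next. Then $k$, $L_k$ and the accumulated errors from (9) and Lemma 4 in the first $k$ blocks are all $o(\sigma_k)$.

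For the arms centred at $W_t$, let $\mathcal E_{l,m}(t)$ be the event that:

* $\mathcal B_l,\dots,\mathcal B_m$ hold, and the links between these blocks are good;
* both arms reach the start of block $m$ within time $e^{-2\sigma_m}$.

Let $\mathcal E_m(t)$ be $\mathcal E_{1,m}(t)$ with the chain closed. By (9),
$$P(\mathcal E_m)\ge P(\mathcal E_{l,m})\,e^{-o(\sigma_l)}\prod_{k<l}P_k,\qquad P(\mathcal E_m)\ge e^{-(I+o(1))\sigma_m}. \tag{16}$$
On $\mathcal E_{l,m}$ both arms finish block $l$ within time
$$\tau_l=C\sum_{k\ge l}L_k^2e^{-2\sigma_k}=e^{-2\sigma_l+o(\sigma_l)}.$$

*Two times.* Let $0<\Delta=t'-t\le1$, and let $l$ be the least index with $\tau_l\le\Delta/2$. Then $\Delta=e^{-2\sigma_l+o(\sigma_l)}$. We claim that, uniformly in $m$,
$$P(\mathcal E_m(t)\cap\mathcal E_m(t'))\le C'\Delta^{-I/2-o(1)}\,P(\mathcal E_m)^2, \tag{17}$$
where $o(1)$ refers to $\Delta\to0$. For $l>m$ this follows from (16).

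For $l\le m$, the events $\mathcal E_{l,m}(t)$ and $\mathcal E_{l,m}(t')$ depend on disjoint increments and are independent. They are decided at stopping times of the four arms, up to which each arm stays within $e^{3-\sigma_l}$ of its centre. The remaining increments in $[t-\Delta/2,t'+\Delta/2]$ are free Brownian increments. So, given both events, the path on this interval has diameter at most
$$8e^{3-\sigma_l}+\sigma_l\sqrt\Delta=e^{-\sigma_l+o(\sigma_l)},$$
except with probability $Ce^{-c\sigma_l^2}$.

When this bound holds, the arms from $W_t$ are still at least one level below the start of a block $l'<l$ with $\sigma_{l'}=\sigma_l-o(\sigma_l)$. (For bounded $l$ we use no further blocks.) By the strong Markov property and Harnack's inequality, $\mathcal B_{l'},\dots,\mathcal B_1$ have conditional probability at most $\prod_{k\le l'}CP_k$. The left side of (17) is therefore at most
$$P(\mathcal E_{l,m})^2\Big[\prod_{k\le l'}CP_k+Ce^{-c\sigma_l^2}\Big].$$
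Dividing by the square of the first bound in (16) leaves $e^{(I+o(1))\sigma_l}$, which proves (17).

*The limit set.* Put $\nu_m(dt)=1_{\mathcal E_m(t)}\,dt/P(\mathcal E_m)$ on $[0,1]$. Its mean mass is 1. By (17), the second moment of its mass and the mean of its energy $\iint|t-t'|^{-\beta}d\nu_m\,d\nu_m$ are bounded.

By the Paley–Zygmund, Markov and Fatou inequalities, the following event has positive probability: infinitely many $\nu_m$ have mass at least $1/2$ and energy below a fixed constant. On this event a weak limit point has a support $\mathcal T$ of dimension at least $\beta$.

The scaling $W_t\mapsto2W_{t/4}$ is ergodic. So almost surely the event occurs for infinitely many of the paths $2^jW_{4^{-j}t}$. Near the origin $K$ agrees with the infinite trace. For large $j$, Lemma 4 therefore applies to $\rho$ in all the rescaled chains.

Each $t\in\mathcal T$ is a limit of times $t_m$ at which $\mathcal E_m$ holds. At the outermost block, $\rho^*$ lies between a positive random constant and 1, uniformly in the centre, because $\rho>0$ on the dense open complement of $K$. Lemma 4 then gives $\rho^*(W_{t_m},r)=r^{a+o(1)}$ at the levels of the first $m$ blocks, with an error independent of $m$ and $t_m$.

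Monotonicity in $r$ and $\sigma_{k+1}/\sigma_k\to1$ fill in the other radii. The inclusions $B(W_t,r/2)\subset B(W_{t_m},r)\subset B(W_t,2r)$, valid for large $m$, transfer the estimate to $t$. ∎

Let $\beta\uparrow1-I(a)/2$. Kaufman's theorem gives $\dim_HE_{1+a}\ge2-I(a)$, which completes part (a). Part (b) follows from (14) and Lemma 6 with $a$ approaching $a_\pm$.

### 4.3. Site averages

By (13), Markov's inequality and the Borel–Cantelli lemma, the times at which $r^{a+\delta}\le\bar\rho(W_t,r)\le r^a$ have total length at most
$$r^{\max(I_-(a+\delta),\,I_+(a))-\delta}$$
for all small $r=e^{-N}$. By (14), only exponents within $\delta$ of $[a_-,a_+]$ occur. This bounds $\mathcal M_n(r)$ from above, and monotonicity of $\bar\rho$ in $r$ covers the other radii.

Conversely, take the set $\mathcal T$ of Lemma 6. Its lower Minkowski dimension is at least $\beta$. So its $r^{2+\delta}$-neighbourhood has length at least $r^{(2+\delta)(1-\beta+\delta)}$ for all small $r$. On that neighbourhood $\bar\rho(W_t,r)=r^{a+o(1)}$, by Lévy's modulus.

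Using rational $a$ and $\beta$, we obtain almost surely, for all $n$ at once,
$$\lim_{r\to0}\frac{\ln\mathcal M_n(r)}{\ln r}=\min_{a_-\le a\le a_+}[na+I(a)]. \tag{18}$$

The function $I$ is convex and finite on $(0,\infty)$, and it vanishes between $a_-$ and $a_+$. So $n_\pm$ are finite and $n_-<0<n_+$. For $n\in[n_-,n_+]$ the infimum in (2) is attained in $[a_-,a_+]$, and (18) equals $\lambda(n)$.

For $n>n_+$ the minimum in (18) is at $a_-$, and it strictly exceeds (2). The case $n<n_-$ is the same with $a_+$. Finally $\lambda(n_+)=2+n_+a_->2$, whereas concavity gives $\lambda(2)\le2\lambda(1)=2$. Hence $n_+>2$, and Theorem 2 is proved. ∎

## 5. Conclusions

We have shown that for a random walk absorber in $d=3$, the ensemble spectral function has its standard geometric meaning on the whole interval where it is positive. Negative values of $f$ mark Hölder exponents that almost surely occur nowhere in the interior of the chain. The interval is bounded on both sides, by
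$$\alpha_-=1+\sup_{n>0}\frac{\lambda(n)-2}{n}>1,\qquad\alpha_+=1+\inf_{n<0}\frac{\lambda(n)-2}{n}<\infty .$$
Thus a single absorber never reaches the value $\alpha_{\min}=d-2$ discussed in [4], and none of its interior points is screened faster than a fixed power.

The substitution of the ensemble average for the site average, made in [3,4], is exact for $n_-\le n\le n_+$ and fails for every other order. As an illustration outside the proof, the simulated value $\lambda(7)=4.28(8)$ of [6] suggests $\alpha_-\gtrsim1.3$.

Our method gives no new terms of the $\varepsilon$-expansion and no numerical value of $\alpha_+$. It does not decide whether $f$ is smooth or strictly concave on the decreasing branch, or whether $E_{\alpha_\pm}$ is empty. The self-avoiding absorber remains open, since the proofs rely on the Markov property of the chain.
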